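\documentclass{article}
\usepackage[a4paper,margin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\m}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\HT}{\operatorname{HT}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
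\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\aeq}{\stackrel{a}{=}}

\begin{document}
\title{Non-abelian Torelli theorems for the Hodge--Tate filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ be a complete algebraically closed extension of $\Q_p$. We show that for two classes of varieties over $C$, both of arbitrary dimension, the Hodge--Tate filtrations of the finite \'etale covers determine the variety. No Galois action is involved.

First, dominant morphisms from a smooth projective variety to a proper hyperbolic polycurve correspond bijectively to non-degenerate outer homomorphisms of geometric fundamental groups that respect these filtrations. This implies a Hom-form of Grothendieck's anabelian conjecture for such polycurves over all subfields of discretely valued fields of mixed characteristic. Second, a variety with very ample cotangent bundle is determined by the cohomology of its abelian $p$-covers together with its analytic classes.

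Both results come from a statement about tangent spaces in the Albanese variety. We prove it by bounding the $v$-cohomology of a tower that is perfectoid at most of its points.
\end{abstract}

\section{Introduction}
Let $C$ be a complete algebraically closed extension of $\Q_p$. By a variety we mean a connected smooth projective one. For a variety $X$ over $C$, write $\pi_X$ for its \'etale fundamental group. The cohomology
\[H^i(X,C):=H^i_{\et}(X,\Q_p)\otimes C=H^i_v(X,\O)\]
carries the increasing Hodge--Tate filtration $\Fil_\bullet$, with $\gr_j=H^{i-j}(X,\Omega^j_X)$. Its first step $\Fil_0=H^i_{\an}(X,\O)$ consists of the \emph{analytic} classes.

In \cite{Heu}, Heuer builds the $p$-adic Simpson correspondence of rank one from the case $i=1$. A character $\chi\colon\pi_X\to 1+\m$ defines a $v$-line bundle, whose Higgs field is the image of $\log\chi$ in $\gr_1H^1(X,C)$. Thus the Hodge--Tate filtrations of the finite \'etale covers of $X$ are an extra structure on the profinite group $\pi_X$. In degree one, this structure records which characters of open subgroups come from analytic line bundles. The group $\pi_X$ does not change when $X$ moves in a family, so one is led to ask:

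\begin{Question}\label{q}
How much of $X$ is remembered by $\pi_X$, or by the \'etale homotopy type, together with the Hodge--Tate filtrations of all finite \'etale covers?
\end{Question}

For an abelian variety with good reduction, these data amount to its $p$-divisible group over $\O_C$, by Scholze--Weinstein \cite[Theorem~B]{SW13}. They do not even determine the isogeny class. Our results say that hyperbolic varieties behave very differently.

\subsection{Morphisms to polycurves}
A \emph{proper hyperbolic polycurve}, or \emph{polycurve} for short, is a variety $Y$ that admits a tower of smooth proper morphisms
\[Y=Y^{(n)}\to Y^{(n-1)}\to\dots\to Y^{(0)}=\text{point}\]
whose geometric fibres are connected curves of genus $\geq2$. Products of curves and Kodaira fibrations are examples. Polycurves are \'etale $K(\pi,1)$-spaces. Hence a continuous homomorphism $\alpha\colon\pi_X\to\pi_Y$ induces, for every open subgroup $N\subseteq\pi_Y$, a ring homomorphism
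\begin{equation}\label{eq:alpha}
\alpha^*\colon H^*(Y_N,C)\to H^*(X_N,C).
\end{equation}
Here $Y_N\to Y$ and $X_N\to X$ are the connected covers attached to $N$ and $\alpha^{-1}(N)$.

\begin{Definition}
We call $\alpha$ \emph{Hodge--Tate} if all the maps \eqref{eq:alpha} send $\Fil_j$ to $\Fil_j$ for all $j$. We call $\alpha$ \emph{non-degenerate} if $\alpha^*H^{2n}(Y,C)\not\subseteq\Fil_{n-1}$, where $n=\dim Y$.
\end{Definition}
If $\dim X=n$, non-degeneracy just says that $\alpha$ has non-zero degree.

\begin{Theorem}\label{t:A}
Let $X$ be a variety and $Y$ a polycurve over $C$. Then $f\mapsto f_*$ is a bijection
\[
\left\{\begin{array}{c}\text{dominant morphisms}\\ X\to Y\end{array}\right\}\xrightarrow{\ \sim\ }
\left\{\begin{array}{c}\text{non-degenerate Hodge--Tate}\\ \text{homomorphisms }\pi_X\to\pi_Y\end{array}\right\}\Big/\text{conjugation}.
\]
In particular, if $X$ is also a polycurve, then isomorphisms $X\cong Y$ correspond to outer isomorphisms $\pi_X\cong\pi_Y$ that identify the Hodge--Tate filtrations.
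\end{Theorem}

\begin{Remark}
Non-degeneracy cannot be replaced by openness. Let $Y$ be a curve of genus $g\geq 2$ and $X$ a Mumford curve of genus $2g$. There is a surjection $\alpha\colon\pi_X\to\pi_Y$ that factors through the profinite completion of the Schottky group of $X$. All the maps \eqref{eq:alpha} then land in $\Fil_0$. So $\alpha$ is Hodge--Tate, but it does not come from a morphism.
\end{Remark}

Over a discretely valued field, the Galois action determines the Hodge--Tate filtration. Theorem~\ref{t:A} therefore has an anabelian consequence, in which the residue field plays no role.

\begin{Corollary}\label{c:Galois}
Let $K$ be a subfield of a complete discretely valued field of characteristic $0$ whose residue field has characteristic $p$. Let $X$ and $Y$ be smooth, projective and geometrically connected over $K$, and assume that $Y_{\overline K}$ is a polycurve of dimension $n$. Then dominant $K$-morphisms $X\to Y$ correspond bijectively to $\pi_1(Y_{\overline K})$-conjugacy classes of continuous homomorphisms $\pi_1(X)\to\pi_1(Y)$ over $\Gal(\overline K/K)$ which induce a non-zero map on $H^{2n}(Y_{\overline K},\Q_p)$.
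\end{Corollary}

\subsection{Varieties with ample cotangent bundle}
Our second result needs no asphericity and only uses abelian covers. Let $Y$ be a variety of dimension $d\geq1$ with Albanese variety $A$, and set $\Lambda_Y:=T_pA$. This is the maximal torsion-free abelian pro-$p$ quotient of $\pi_Y$. If $\Omega^1_Y$ is globally generated, every tangent space $T_yY$ is a subspace of $\Lie A$. We then have the \emph{Gauss map} on tangent lines
\[\P(T_Y)\to\P(\Lie A),\]
whose image we denote by $\Tan(Y)$. The Gauss map is finite if and only if $\Omega^1_Y$ is ample. We call $\Omega^1_Y$ very ample if the Gauss map is an embedding.

In Definition~\ref{d:abelian} we introduce \emph{abelian Hodge--Tate maps} from $X$ to $Y$. Such a map consists of a homomorphism $\Lambda_X\to\Lambda_Y$ and of pullback maps on $H^d$ with coefficients in $\Lambda_Y$-modules. It is required to preserve analytic classes in $H^1$ with trivial coefficients, and in $H^d$ with coefficients in characters of finite order. Any map of \'etale homotopy types that respects the Hodge--Tate filtrations of abelian $p$-covers defines one.

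\begin{Theorem}\label{t:B}
Let $X$ and $Y$ be varieties of dimension $d$ over $C$ whose cotangent bundles are ample and globally generated. Suppose that there is an abelian Hodge--Tate map from $X$ to $Y$ for which $\Lambda_X\to\Lambda_Y$ is an isomorphism.
\begin{enumerate}
\item The induced isomorphism of Lie algebras identifies $\Tan(X)$ with $\Tan(Y)$.
\item If both Gauss maps are birational onto their images, for example if both cotangent bundles are very ample, then $X\cong Y$.
\end{enumerate}
\end{Theorem}

Every variety of positive dimension is dominated by one of the same dimension whose Gauss map is as in part~2 (Example~\ref{ex}). Although the Hodge--Tate structure on $\Lambda_Y$ does not determine $A$, the theorem recovers $Y$, and with it $A$.

\begin{Remark}
We do not prove that the isomorphism in Theorem~\ref{t:B} induces the given map $\Lambda_X\to\Lambda_Y$. Nor do we answer Question~\ref{q} for arbitrary $K(\pi,1)$-varieties of general type: our method needs $1$-forms, on the variety or on the fibres of a fibration.
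\end{Remark}

\subsection{Strategy and earlier work}
Given an abelian Hodge--Tate map, we choose a small $d$-dimensional polydisc $U\subseteq X$. Integrating $1$-forms gives a map $g\colon U\to A$. We pull back the perfectoid cover $\varprojlim_{[p]}A$ along the difference of $Y\to A$ and $g$, and restrict to the Gauss point of $U$. This produces a tower of proper rigid spaces of dimension $d$.

If the tangent space of $g(U)$ meets few tangent spaces of $Y$, this tower has perfectoid residue fields outside a small closed subset. Its cohomology in degree $d$ is then generated by analytic classes of finite level. But the given map provides a non-zero functional on this cohomology that kills all such classes. This contradiction proves Theorem~\ref{t:tangent}. Theorem~\ref{t:B} follows, and so does Theorem~\ref{t:A} when $Y$ is a curve.

For polycurves we argue by induction. The main point is that the Hodge--Tate condition passes to the fibres. We deduce this from the self-intersection formula for the diagonal and the non-vanishing of the Euler characteristic of the base.

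The closest earlier result is Mochizuki's theorem \cite[Theorem~A]{Moc99} on morphisms to hyperbolic curves over sub-$p$-adic fields; see also \cite{Fal98}, and \cite{Moc03} for isomorphisms over larger fields. Two of our ideas are his: to recover a curve from its canonical embedding via Hodge--Tate theory, and to test this embedding at a point with imperfect residue field. His proof also uses the arithmetic of the base field, and this is the part that we replace. For polycurves, Hoshi \cite{Hos} proved the isomorphism conjecture over sub-$p$-adic fields in dimension at most four. Schmidt--Stix \cite{SS} treat strongly hyperbolic Artin neighbourhoods over finitely generated fields, using \'etale homotopy types. Over $\mathbb C$, one may compare with Siu's rigidity theorem \cite{Siu}, the Torelli theorem of Hain and Pulte \cite{Hai}, and \cite{Wan}.

Bounding the cohomology of a perfectoid tower by the dimension of its topological space is an argument of Scholze \cite[\S IV.2]{Sch15}. Variants that only assume perfectoid stalks are due to He \cite{He}. The relation between perfectoidness of covers of abelian varieties and the Hodge--Tate map is studied in \cite{BCH}.

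\subsection*{Notation}
We fix an isomorphism $\Z_p(1)\cong\Z_p$ over $C$ and omit Tate twists. Almost mathematics refers to the maximal ideal $\m\subseteq\O_C$, and $\aeq$ denotes an almost isomorphism. We identify varieties over $C$ with their adic spaces and diamonds. Homomorphisms of profinite groups are continuous. The universal pro-finite-\'etale cover of $X$ is $\wt X$, with $\pi_X$ acting on the right. We write $\pt_X$ for the cohomology class of a point, $\P(V)$ for the space of lines in $V$, and set $\dim\emptyset=-\infty$.

\section{Preparations}
We use the following results throughout.
\begin{itemize}
\item For an affinoid perfectoid space $V$ over $C$, we have $\RG_v(V,\O^+/p^n)\aeq\O^+(V)/p^n$ \cite[Proposition~8.8]{Sch17}. So if $\wt V\to V$ is a torsor under a profinite group $\Gamma$ and $\wt V$ is affinoid perfectoid, the Cartan--Leray sequence gives
\begin{equation}\label{eq:CL}
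\RG_v(V,\O^+/p^n)\aeq\RG_{\cts}(\Gamma,\O^+(\wt V)/p^n).
\end{equation}
\item For $X$ smooth and proper over a complete algebraically closed field $C'/\Q_p$, we have $\RG_{\et}(X,\Z/p^n)\otimes\O_{C'}/p^n\aeq\RG_v(X,\O^+/p^n)$. This is the Primitive Comparison Theorem \cite[Theorem~5.1]{Sch13a}.
\item For $X$ smooth over $C$ and $\nu\colon X_v\to X_{\et}$, there are isomorphisms $R^j\nu_*\O=\Omega^j_X$, compatible with pullbacks and products. The resulting map $\HT\colon H^1_v(X,\O)\to H^0(X,\Omega^1)$ sends the Kummer class of a unit $u$ to $du/u$ \cite[Proposition~3.23, Lemma~3.24]{Sch13b}. For a variety, the Leray spectral sequence of $\nu$ degenerates for dimension reasons, and $\Fil_\bullet$ is its filtration.
\item The cohomological dimension of a spectral space is at most its Krull dimension \cite[Corollary~4.6]{Sche}.
\end{itemize}

\subsection{The Hodge--Tate filtration}
\begin{Lemma}\label{l:fil}
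Let $W$ and $B$ be varieties over $C$, and let $e=\dim B$.
\begin{enumerate}
\item Pullbacks preserve $\Fil_\bullet$, and $\Fil_i\cup\Fil_j\subseteq\Fil_{i+j}$.
\item For the Poincar\'e pairing on $H^*(B,C)$ we have $\Fil_{j-1}^\perp=\Fil_{e-j}$.
\item Let $q\colon W\to B$ be a morphism. Then $q^*$ is strict, that is, $\operatorname{im}(q^*)\cap\Fil_j=q^*\Fil_j$. Likewise, the endomorphism $u=-\cup q^*\pt_B$ of $H^*(W,C)$ satisfies $\operatorname{im}(u)\cap\Fil_{j+e}=u(\Fil_j)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part 1 holds for any Leray filtration of a sheaf of rings. Since $H^{2e}(B,C)=\gr_e$, it gives the inclusion $\supseteq$ in part~2. Both sides have the same dimension by Serre duality.

A filtered map of finite-dimensional spaces is strict if it has the same rank as its associated graded map. In part 3, the graded maps are the corresponding maps on Hodge cohomology, up to a non-zero scalar. The ranks agree by the Lefschetz principle and the Hodge decomposition over $\mathbb C$.
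\end{proof}
In particular, a class lies in $\Fil_j$ as soon as its pullback to a finite \'etale cover does.

\subsection{Torsors on a polydisc}
\begin{Lemma}\label{l:disc}
Let $U=\Spa C\langle T_1,\dots,T_d\rangle$ and let $\chi\in H^1(U,\Z_p)$ satisfy $\HT(\chi)=0$. Then $\chi$ vanishes on a smaller polydisc around the origin.
\end{Lemma}
\begin{proof}
We first note that $\HT(H^1(U,\Z_p))$ is bounded for the Gauss norm. Indeed, this can be checked on the torus $\mathbb T=\{|T_i|=1\}$. There the toric tower shows that $H^1_v(\mathbb T,\O^+)$ modulo torsion is almost finite free over $\O^+(\mathbb T)$ \cite[Lemma~5.5]{Sch13a}. Let $|p|^{-c}$ be a bound, with $c\in\mathbb N$.

As $\operatorname{Pic}(U)=0$, the class $\chi$ is congruent modulo $p^n$ to the Kummer class of a unit $u_n=1+\sum_{I\neq0}a_IT^I$. Then $du_n/u_n$, and hence $du_n$, has norm at most $|p|^{n-c}$. It follows that $|a_I|\leq|p|^{n-c-\deg I}$. On the polydisc of radius $|p|^{c+3}$ we therefore have $u_n\in1+p^{n+2}\O^+$, so $u_n$ is a $p^n$-th power there. This radius does not depend on $n$.
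\end{proof}

\subsection{Residue fields in towers}
Let $(W_m)_{m\geq0}$ be a tower of finite \'etale covers of rigid spaces over a complete extension of $C$. For $w=(w_m)\in\varprojlim|W_m|$, let $(L_w,L_w^+)$ be the completed union of the residue fields of the points $w_m$.

\begin{Lemma}\label{l:stalk}
With $V$ running through the open neighbourhoods of $w_m$ in $W_m$, we have
\[\varinjlim_{m,V}H^k_v(V,\O^+/p^n)\aeq H^k_v(\Spa(L_w,L_w^+),\O^+/p^n).\]
\end{Lemma}
\begin{proof}
We may assume that $W_0$ is affinoid and that the $V$ are rational. Their limit as a diamond is $\Spa(L_w,L_w^+)$. By \cite[Lemma~10.1.6]{SW20} there is an affinoid perfectoid torsor over $W_0$ under a profinite group. Its pullbacks to the $V$ and to their limit are affinoid perfectoid. Now use \eqref{eq:CL}, whose right-hand side commutes with the colimit.
\end{proof}

\begin{Lemma}\label{l:perf}
Let $B=A\times\G_m^j$, where $A$ is an abelian variety over $C$. Let $W\to B$ be a morphism of rigid spaces, and set $W_m=W\times_{B,[p^m]}B$. If $W\to B$ is unramified at $w_0$, then $L_w$ is perfectoid.
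\end{Lemma}
\begin{proof}
There is a perfectoid tilde-limit $\wt B\sim\varprojlim_{[p]}B$. For $A$ this is \cite[Theorem~1]{BGH}, and for $\G_m$ it is clear. So if $b=(b_m)$ is the image of $w$, the field $L_b$ is a completed residue field of $\wt B$, and is perfectoid.

An unramified map induces finite extensions of completed residue fields \cite[\S\S1.5--1.7]{Hub}. The completed residue field of $w_m$ is a compositum of those of $w_0$ and $b_m$. Hence $L_w$ is finite over $L_b$, and so it is perfectoid.
\end{proof}

\section{Tangent spaces and analytic classes}
Let $Y$ be a variety of dimension $d\geq1$ over $C$, with Albanese map $a\colon Y\to A$. Put $\Lambda=T_pA$ and $Y_m=Y\times_{A,[p^m]}A$. A discrete $p$-primary $\Lambda$-module $M$ defines an \'etale sheaf on $Y$, which we again denote by $M$. Every such module is the union of its finite submodules.

For a character $t\colon\Lambda\to C^\times$ of finite order, let $\Z_p[t]$ be the ring generated by its values, with $\Lambda$ acting through $t$. Set
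\[H^d(Y,\O_C(t)):=\Big(\varprojlim_nH^d(Y,\Z_p[t]/p^n)\Big)\otimes_{\Z_p[t]}\O_C,\]
and let $H^d(Y,C(t))$ be obtained by inverting $p$. The $v$-line bundle $L_t$ attached to $t$ is trivial on some $Y_m$, so it is analytic. Passing to direct summands in the cohomology of $Y_m$ gives $H^d(Y,C(t))=H^d_v(Y,L_t)$. We call a class in this space \emph{analytic} if it lies in the subspace $H^d_{\an}(Y,L_t)$. Equivalently, its pullback to $Y_m$ lies in $\Fil_0$. The same terms apply to characters of finite $p$-power order on any variety.

\begin{Definition}\label{d:abelian}
Let $X$ be a variety over $C$. An \emph{abelian Hodge--Tate map} from $X$ to $Y$ consists of a homomorphism $\varphi\colon\pi_X\to\Lambda$ and of homomorphisms
\[\psi\colon H^d(Y,M)\to H^d(X,\varphi^*M),\]
natural in the finite $p$-primary $\Lambda$-module $M$, such that:
\begin{enumerate}[(a)]
\item the composition $H^d(\Lambda,M)\to H^d(Y,M)\xrightarrow{\psi}H^d(X,\varphi^*M)$ is the pullback along $\varphi$;
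\item the map $\varphi^*\colon H^1(Y,C)=\Hom(\Lambda,C)\to H^1(X,C)$ preserves analytic classes;
\item for every $t$ of finite order, $\psi\colon H^d(Y,C(t))\to H^d(X,C(t\varphi))$ preserves analytic classes.
\end{enumerate}
\end{Definition}

By passing to colimits, $\psi$ extends to all discrete $p$-primary modules. By (b), the map $\varphi^*$ induces a linear map on $\gr_1$,
\[\beta\colon H^0(A,\Omega^1)=H^0(Y,\Omega^1)\to H^0(X,\Omega^1).\]
Dually we get a map $\beta_x\colon T_xX\to\Lie A$ for each $x\in X(C)$. If $(\varphi,\psi)$ comes from a morphism $f$, then $\beta_x$ is the derivative of $a\circ f$, so its image lies in a tangent space of $Y$. The following theorem recovers part of this in general.

\begin{Theorem}\label{t:tangent}
Assume that $\Omega^1_Y$ is globally generated, and let $(\varphi,\psi)$ be an abelian Hodge--Tate map from $X$ to $Y$. Let $x\in X(C)$ and let $E\subseteq\beta_x(T_xX)$ be a subspace of dimension $d$. Then for some $1\leq k\leq d$, the closed subset
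\[D_k(E):=\{y\in Y\mid\dim(T_yY\cap E)\geq k\}\]
is non-empty of dimension at least $d-k$.
\end{Theorem}

The proof takes up the next three subsections. We argue by contradiction and assume
\begin{equation}\label{eq:small}
\dim D_k(E)<d-k\qquad\text{for all }1\leq k\leq d.
\end{equation}

\subsection{The twisted tower}
Choose a map $U=\Spa C\langle T_1,\dots,T_d\rangle\to X$ sending $0$ to $x$, such that $\beta_x$ maps $T_0U$ isomorphically onto $E$. Global $1$-forms on $X$ are closed. After shrinking $U$, we can therefore integrate the forms $\beta(\omega)$ to a map $U\to\Lie A$ and compose it with the exponential of $A$. This yields
\[g\colon U\to A\qquad\text{with}\qquad g^*\omega=\beta(\omega)|_U\quad\text{for all }\omega\in H^0(A,\Omega^1).\]
For $\chi\in\Hom(\Lambda,\Z_p)=H^1(A,\Z_p)$, the classes $g^*\chi$ and $\varphi^*\chi|_U$ have the same image under $\HT$. By Lemma~\ref{l:disc}, applied to a basis, we may shrink $U$ so that they are equal for all $\chi$. Then the $\Lambda$-torsor on $U$ defined by $\varphi$ is the pullback of $\varprojlim_{[p]}A$ along $g$. We rescale the $T_i$ so that $U$ is again the unit polydisc.

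Let $F$ be the completed residue field of the Gauss point of $U$. Define
\[S=\Spa(F,\O_F),\qquad S_m=S\times_{g,A,[p^m]}A,\qquad M_m=\O^+(S_m),\qquad M=\varinjlim_mM_m.\]
The map $g$ is unramified at $0$, hence at the Gauss point. By Lemma~\ref{l:perf}, the $\Lambda$-torsor $S_\infty=\varprojlim S_m$ is the product of a profinite set with the spectrum of a perfectoid field. So it is affinoid perfectoid, with $\O^+(S_\infty)/p^n=M/p^n$.

The tower that we study is
\[Z_m:=(Y_m\times S_m)/(\Lambda/p^m),\]
where the group acts diagonally. Each $Z_m$ is a smooth proper rigid space of dimension $d$ over $F$. It is the pullback of $[p^m]\colon A\to A$ to $Y_F=Y\times S$ along
\[\delta\colon Y\times U\to A,\qquad(y,u)\mapsto a(y)-g(u).\]
A $\Lambda$-equivariant function from $Y_m$ to $M_m$ gives an invariant function on $Y_m\times S_m$. This defines a map from the pullback of the sheaf $M_m/p^n$ on $Y$ to the sheaf $\O^+/p^n$ on $Z_m$. We obtain
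\[\kappa\colon H^d(Y,M/p^n)\to\mathcal H_n:=\varinjlim_mH^d_v(Z_m,\O^+/p^n).\]

\begin{Lemma}\label{l:kappa}
The map $\kappa$ is an almost isomorphism.
\end{Lemma}
\begin{proof}
Apply the Primitive Comparison Theorem over a completed algebraic closure of $F$ and take Galois cohomology. As $\RG(Y_m,\Z/p^n)$ is a perfect complex, this gives
\[\RG_v(Y_m\times S_{m'},\O^+/p^n)\aeq\RG(Y_m,\Z/p^n)\otimes^L_{\Z/p^n}\RG_v(S_{m'},\O^+/p^n).\]
Since $S_\infty$ is affinoid perfectoid, the colimit over $m'$ of the last factor is almost $M/p^n$, which is flat over $\Z/p^n$. Hence for all $j$ we have
\[\varinjlim_mH^j(Y_m,M_m/p^n)\aeq\varinjlim_mH^j_v(Y_m\times S_m,\O^+/p^n).\]
Now compare the Hochschild--Serre spectral sequences of $Y_m\to Y$ and $Y_m\times S_m\to Z_m$, and pass to the colimit over $m$.
\end{proof}

\subsection{Analytic classes generate}
\begin{Proposition}\label{p:generate}
Under assumption \eqref{eq:small}, the map $\varinjlim_mH^d_{\an}(Z_m,\O^+)\to\mathcal H_n$ is almost surjective.
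\end{Proposition}
\begin{proof}
The condition $\dim\ker(d\delta)\geq k$ defines a closed subset of $Y\times\Spec\O(U)$. Its fibre over the origin is $D_k(E)$. Let $D_k\subseteq Y_F$ be its fibre over $F$. Fibre dimension is upper semicontinuous for proper maps, so $\dim D_k<d-k$ for $1\leq k\leq d$.

The space $Z_\infty:=\varprojlim|Z_m|$ is spectral of Krull dimension at most $d$. The preimage $D_{k,\infty}$ of $D_k$ is closed, of Krull dimension at most $\dim D_k$. The Leray spectral sequences from the $v$-topology to the analytic topology of $Z_m$ give in the colimit a spectral sequence
\[E_2^{ik}=H^i(Z_\infty,\mathcal R^k)\Rightarrow\varinjlim_mH^{i+k}_v(Z_m,\O^+/p^n).\]
By Lemma~\ref{l:stalk}, the stalk of $\mathcal R^k$ at $z$ is almost $H^k_v(\Spa(L_z,L_z^+),\O^+/p^n)$.

Let $1\leq k\leq d$ and $z\notin D_{k,\infty}$. We claim that this stalk is almost zero. At the image of $z$ in $Y\times U$, the kernel of $d\delta$ has some dimension $j<k$. It injects into the tangent space of $U$, because $a$ is unramified. So there are $j$ of the coordinates, say $T_1,\dots,T_j$, such that the map $(\delta,T_1,\dots,T_j)$ to $A\times\G_m^j$ is unramified at this point. By Lemma~\ref{l:perf}, adjoining the $p$-power roots of these coordinates defines an affinoid perfectoid $\Z_p^j$-torsor over $\Spa(L_z,L_z^+)$. The group $\Z_p^j$ has cohomological dimension $j<k$, so the claim follows from \eqref{eq:CL}.

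Thus $\m\otimes\mathcal R^k$ is supported on $D_{k,\infty}$, which has cohomological dimension less than $d-k$. Consequently $E_2^{d-k,k}\aeq0$ for $1\leq k\leq d$, and $H^d(Z_\infty,\mathcal R^0)\to\mathcal H_n$ is almost surjective.

Let $\mathcal A$ be the colimit on $Z_\infty$ of the pullbacks of the analytic sheaves $\O^+_{Z_m}/p^n$. Its stalk at $z$ is $L_z^+/p^n$. Outside $D_{1,\infty}$, the field $L_z$ is perfectoid, so $\mathcal A\to\mathcal R^0$ is an almost isomorphism there. The cokernel of this map therefore has almost vanishing $H^d$. As $H^d(Z_\infty,-)$ is right exact, it follows that
\[\varinjlim_mH^d_{\an}(Z_m,\O^+/p^n)=H^d(Z_\infty,\mathcal A)\to H^d(Z_\infty,\mathcal R^0)\]
is almost surjective. Finally, $H^d_{\an}(Z_m,\O^+)\to H^d_{\an}(Z_m,\O^+/p^n)$ is surjective, because $|Z_m|$ has cohomological dimension at most $d$.
\end{proof}

The last step is the reason for working over the Gauss point and in degree $d$. It lifts torsion classes to characteristic zero, where condition (c) applies.

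\subsection{A functional that kills analytic classes}
The restriction of $\varphi^*(M_m/p^n)$ to $S$ is the sheaf of $\Lambda$-equivariant functions $S_m\to M_m/p^n$. Evaluation on the diagonal of $S_m\times S_m$ maps it to $\O^+/p^n$. This defines
\[\varepsilon\colon H^d(X,\varphi^*(M/p^n))\to H^d_v(S,\O^+/p^n).\]

Let $F'$ be the perfectoid field obtained from $F$ by adjoining all $p$-power roots of $T_1,\dots,T_d$ and completing. The monomials with exponents in $\Z[\tfrac1p]\cap[0,1)$ form an orthonormal basis of $F'$ over $F$. Taking the coefficient of $1$ is a $\Z_p^d$-equivariant retraction $\O_{F'}\to\O_F$. By \eqref{eq:CL} we obtain a surjection of almost modules
\[\lambda\colon H^d_v(S,\O^+/p^n)\aeq H^d(\Z_p^d,\O_{F'}/p^n)\to H^d(\Z_p^d,\O_F/p^n)=\O_F/p^n.\]
The map $\psi$ is $\O_C$-linear by naturality. Using Lemma~\ref{l:kappa}, we can thus form the almost morphism $\lambda\circ\varepsilon\circ\psi\circ\kappa^{-1}$. This is a linear map $\m\otimes\mathcal H_n\to\O_F/p^n$. Evaluating it on elements $p\otimes z$ gives honest linear maps
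\[\tau_n\colon\mathcal H_n\to\O_F/p^n,\]
which are compatible as $n$ varies.

\begin{Lemma}\label{l:nonzero}
The image of $\tau_n$ contains $p^2$.
\end{Lemma}
\begin{proof}
By (a), the composition of $\varepsilon\circ\psi$ with $H^d(\Lambda,M/p^n)\to H^d(Y,M/p^n)$ is the Cartan--Leray map for $S_\infty\to S$. It is an almost isomorphism by \eqref{eq:CL}. So $\lambda\circ\varepsilon\circ\psi\circ\kappa^{-1}$ is almost surjective, which implies the lemma.
\end{proof}

\begin{Lemma}\label{l:kill}
The map $\tau_n$ vanishes on the image of $H^d_{\an}(Z_m,\O^+)$ for every $m$.
\end{Lemma}
\begin{proof}
The $\tau_n$ combine to a linear map $\tau\colon H^d_v(Z_m,\O^+)\to\O_F$. As $\O_F$ is torsion-free, it suffices to see that $\tau[\tfrac1p]$ kills the image of $H^d_{\an}(Z_m,\O)$.

Decompose $\O(S_m)=\bigoplus_tF_t$ into eigenspaces for the characters $t$ of $\Lambda/p^m$. By the definition of $Z_m$ and flat base change,
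\[H^d_{\an}(Z_m,\O)=\bigoplus_tH^d_{\an}(Y,L_t)\otimes_CF_t.\]
So it is enough to consider classes $c\otimes s$, where $s\in F_t\cap M_m$ and where $c\in H^d(Y,\O_C(t))$ becomes analytic after inverting $p$. View $s$ as a $\Lambda$-linear map $\O_C(t)\to M$. The image of $c\otimes s$ in $\mathcal H_n$ is then $\kappa(s_*c)$, and naturality gives
\[\varepsilon\psi(s_*c)=\varepsilon(s_*\psi(c)).\]
For all $n$, the right-hand side is the reduction of one class $e\in H^d_v(S,\O^+)$. Namely, $e$ is obtained by restricting $\psi(c)\in H^d_v(X,\O^+\otimes t\varphi)$ to $S$ and applying the map $(\O^+\otimes t\varphi)|_S\to\O^+$ defined by $s$.

By (c), the class $\psi(c)$ comes from $H^d_{\an}(X,L_{t\varphi})$ after inverting $p$. Since $|S|$ is a point and $d>0$, its restriction to $S$ is zero after inverting $p$. Hence $e$ is torsion. Then so is $\tau(c\otimes s)\in\O_F$, which must therefore vanish.
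\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tangent}]
Assume \eqref{eq:small}. Proposition~\ref{p:generate} and Lemma~\ref{l:kill} show that $p\tau_n=0$. By Lemma~\ref{l:nonzero}, we get $p^3=0$ in $\O_F/p^n$. This is false for $n=4$.
\end{proof}

\subsection{The case of ample cotangent bundle}
\begin{Corollary}\label{c:tan}
In Theorem~\ref{t:tangent}, assume moreover that $\Omega^1_Y$ is ample. Then $\P(E)\subseteq\Tan(Y)$.
\end{Corollary}
\begin{proof}
Take $k$ as in the theorem. The pairs $(y,\ell)$ with $y\in D_k(E)$ and $\ell$ a line in $T_yY\cap E$ form a closed subset of $\P(T_Y)$ of dimension at least $(d-k)+(k-1)=d-1$. The Gauss map is finite and sends this subset into $\P(E)\cong\P^{d-1}$, hence onto it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
The map $\varphi^*$ is bijective on $H^1$. So $\beta$ is a surjection between spaces of the same dimension, and hence an isomorphism. Applying Corollary~\ref{c:tan} to $E=\beta_x(T_xX)$ for all $x$, we see that $\Tan(X)\subseteq\Tan(Y)$. Both are irreducible of dimension $2d-1$, so they are equal.

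In part 2, we obtain a birational map $\P(T_X)\dashrightarrow\P(T_Y)$. The variety $Y$ is finite over an abelian variety, so it contains no rational curves. Hence the composition $\P(T_X)\dashrightarrow Y$ is a morphism, and it factors through a morphism $X\to Y$. Exchanging $X$ and $Y$ in this construction gives its inverse.
\end{proof}

\begin{Example}\label{ex}
The following is a variant of a construction of Debarre \cite{Deb}. Let $Y_0$ be any variety of dimension $d\geq1$, and $A_0$ an abelian variety of dimension $r\geq4d$. Let $Y\subseteq Y_0\times A_0$ be the intersection of $r$ general members of a very ample linear system that separates $1$-jets at any two distinct points. Then $Y$ is a variety of dimension $d$ that surjects onto $Y_0$.

For two given distinct points $y,y'$ of $Y$, non-injectivity of $T_yY\oplus T_{y'}Y\to\Lie A_0$ is a condition of codimension $r-2d+1>2d$ on the jets. So for general $Y$ it never occurs. Hence $\Omega^1_Y$ is globally generated and the Gauss map is injective. In particular, it is finite and birational onto its image.
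\end{Example}

\section{Morphisms to polycurves}
We recall some standard facts, see \cite[\S2]{Hos} and \cite[\S2]{SS}. Let $Y$ be a polycurve of positive dimension over an algebraically closed field of characteristic $0$, and let $\rho\colon Y\to B$ be the first map of its tower. Then $Y$ is a $K(\pi,1)$, and for each geometric point $b$ of $B$ the sequence
\[1\to\pi_{Y_b}\to\pi_Y\xrightarrow{\rho_*}\pi_B\to1\]
is exact. So the fibres of $\wt Y\to\wt B$ are the universal covers of the fibres of $\rho$. Connected finite \'etale covers of $Y$ are polycurves, and so is $Y\times_BY$. A polycurve contains no rational curves. Its Euler characteristic is a product of factors $2-2g$, so it is non-zero.

\subsection{Equivariant generic points}
Let $X$ be a variety and $Y$ a polycurve over an algebraically closed field $k_0$ of characteristic $0$. Let $\overline L$ be an algebraic closure of $L=k_0(X)$, and put $G=\Gal(\overline L/L)$. A lift $\wt x\in\wt X(\overline L)$ of the generic point defines a surjection $G\to\pi_X$. We can thus regard any $\alpha\colon\pi_X\to\pi_Y$ as a homomorphism on $G$.

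\begin{Definition}
An \emph{$\alpha$-point} is a point $\wt y\in\wt Y(\overline L)$ over the generic point of $Y$ such that $\sigma(\wt y)=\wt y\cdot\alpha(\sigma)$ for all $\sigma\in G$.
\end{Definition}

We will use the following construction twice. Suppose that $\wt b$ is a $\rho_*\alpha$-point of $\wt B$. It embeds $k_0(B)$ into $L$, and the resulting rational map $X\dashrightarrow B$ is a morphism because $B$ has no rational curves. Let $k\subseteq\overline L$ be the algebraic closure of $k_0(B)$. Let $X'$ be the connected component of $X\times_B\Spec k$ with function field $kL$. It is a variety over $k$ by generic smoothness. Then
\begin{equation}\label{eq:G'}
G':=\Gal(\overline L/kL)\ \text{ is normal in }G,
\end{equation}
and $\alpha$ restricts to a homomorphism $\alpha'$ from $\pi_{X'}$ to the fundamental group $\ker\rho_*$ of the curve $Y\times_B\Spec k$. We view $\alpha'$-points as points of $\wt Y$ over $\wt b$.

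\begin{Lemma}\label{l:points}
\begin{enumerate}
\item An $\alpha$-point exists if and only if $\alpha$ is induced, up to conjugation, by a dominant morphism $X\to Y$.
\item There is at most one $\alpha$-point. In particular, the morphism in part 1 is unique.
\item If $\alpha$ is induced by a dominant morphism over an algebraically closed extension of $k_0$, then this morphism is defined over $k_0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
An $\alpha$-point is the same as a compatible system of $\alpha$-equivariant dominant rational maps $X_N\dashrightarrow Y_N$, for $N\subseteq\pi_Y$ open and normal. These are morphisms, as $Y_N$ has no rational curves. This proves part 1.

For part 2, let first $Y$ be a curve. We note that $Y_N$ is not hyperelliptic if $N$ has index greater than $4$. Indeed, a group acting freely on a hyperelliptic curve embeds into $\mathrm{PGL}_2$, and the square of each of its elements has a fixed point. So it has exponent at most $2$, and order at most $4$. Now two morphisms $X_N\to Y_N$ that induce $\alpha$ agree on \'etale $H^1$, hence on $1$-forms. If they are dominant and $Y_N$ is canonically embedded, they are therefore equal.

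In general, two $\alpha$-points have the same image $\wt b$ in $\wt B$ by induction. Both are then $\alpha'$-points, so they agree by the case of curves.

Part 3 follows from part 2, since the conjugates of the morphism under automorphisms over $k_0$ all induce $\alpha$.
\end{proof}

\subsection{The case of curves}
For curves, only the first cohomology is needed.

\begin{Proposition}\label{p:curve}
Let $X$ be a variety and $Y$ a curve of genus $\geq2$ over $C$. Let $\alpha\colon\pi_X\to\pi_Y$ be a homomorphism such that
\begin{enumerate}[(i)]
\item $\alpha^*\colon H^1(Y_N,C)\to H^1(X_N,C)$ preserves $\Fil_0$ for a cofinal set of open subgroups $N$;
\item $\alpha^*H^1(Y,C)\not\subseteq\Fil_0$.
\end{enumerate}
Then $\alpha$ is induced by a dominant morphism.
\end{Proposition}
In the language of \cite{Heu}, condition (i) says that $\alpha$ pulls back characters $N\to1+\m$ with zero Higgs field to characters with zero Higgs field.

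\begin{proof}
By Lemma~\ref{l:fil}, condition (i) holds for all open $N$. Let $N$ be normal of index greater than $4$. Since $H^1(Y_N,M)=H^1(N,M)$, the homomorphism $\alpha$ defines an abelian Hodge--Tate map from $X_N$ to $Y_N$. Here (c) is condition (i) for the subgroup $\ker t\subseteq N$. The associated map $\beta$ is non-zero by (ii).

The Gauss map of $Y_N$ is its canonical embedding. By Corollary~\ref{c:tan} with $d=1$, the linear space $\P(\beta_x(T_xX_N))$ is contained in the canonical curve for every $x$. So it is empty or a point, and it is a point for $x$ in a dense open subset. This defines a rational map
\[X_N\dashrightarrow Y_N,\qquad x\mapsto\P(\beta_x(T_xX_N)).\]
The maps $\alpha^*$ and $\HT$ commute with deck transformations and with pullback to further covers. So these rational maps are $\alpha$-equivariant and compatible as $N$ varies.

Evaluating them at $\wt x$ gives a point $\wt y\in\wt Y(\overline L)$ with $\sigma(\wt y)=\wt y\cdot\alpha(\sigma)$. If $\wt y$ lay over a closed point of $Y$, it would be fixed by $G$. Then $\alpha$ would be trivial, contrary to (ii). So $\wt y$ is an $\alpha$-point.
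\end{proof}

\subsection{Passing to the fibres}
Let $Y$ be a polycurve of dimension $n\geq2$ over $C$, and let $\alpha\colon\pi_X\to\pi_Y$ be non-degenerate and Hodge--Tate. Let $h\in H^2(Y,C)$ be a hyperplane class. It is pulled back from projective space, so it lies in $\Fil_1$. We have
\begin{equation}\label{eq:pt}
h\cup\rho^*\pt_B\in C^\times\cdot\pt_Y.
\end{equation}
The homomorphism $\rho_*\alpha$ is Hodge--Tate. It is also non-degenerate: if $\alpha^*\rho^*\pt_B$ lay in $\Fil_{n-2}$, then $\alpha^*\pt_Y$ would lie in $\Fil_{n-1}$ by \eqref{eq:pt}.

\begin{Proposition}\label{p:fibre}
Suppose that $\rho_*\alpha$ is induced by a dominant morphism $f\colon X\to B$. Let $b\in B(C)$ be a point over which $f$ is smooth, and let $X'$ be a connected component of $X_b$. Then the restriction $\alpha'\colon\pi_{X'}\to\pi_{Y_b}$ of $\alpha$ satisfies conditions (i) and (ii) of Proposition~\ref{p:curve}.
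\end{Proposition}
\begin{proof}
We start with (i). For $N\subseteq\pi_Y$ open and normal, the groups $N\cap\pi_{Y_b}$ are cofinal in $\pi_{Y_b}$. We may replace $X$, $Y$ and $B$ by the covers attached to $\alpha^{-1}(N)$, $N$ and $\rho_*(N)$. It therefore suffices to show that $\alpha'^*\colon H^1(Y_b,C)\to H^1(X',C)$ preserves $\Fil_0$.

Consider the variety $W=X\times_BY$, its projection $q\colon W\to B$, and the inclusion $\iota\colon W_b\to W$ of the fibre. Since $\rho_*\alpha=f_*$, the map $\alpha\times\mathrm{id}$ defines a homomorphism
\[\gamma\colon\pi_W\to\pi_Y\times_{\pi_B}\pi_Y=\pi_{Y\times_BY}.\]
Let $[\Delta_{Y/B}]\in H^2(Y\times_BY,C)$ be the class of the relative diagonal. As $Y\times_BY$ is a $K(\pi,1)$, we can form
\[c:=\gamma^*[\Delta_{Y/B}]\in H^2(W,C).\]
Its restriction to $X'\times Y_b\subseteq W_b$ is $(\alpha'^*\otimes\mathrm{id})[\Delta_{Y_b}]$.

\emph{Step 1: we have $c\cup q^*\pt_B\in\Fil_n$.} Choose a homogeneous basis $(e_i)$ of $H^*(Y,C)$ adapted to the filtration. The class of the diagonal in $Y\times Y$ is $[\Delta_Y]=\sum\pm e_i\otimes e_i^\vee$. If $e_i$ has level $j$, then $e_i^\vee\in\Fil_{n-j}$ by Lemma~\ref{l:fil}.2. Since $\alpha$ is Hodge--Tate, it follows that
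\[(\alpha^*\otimes\mathrm{id})[\Delta_Y]\in\Fil_nH^{2n}(X\times Y,C).\]
The normal bundle of $Y\times_BY$ in $Y\times Y$ is the pullback of $T_B$. By the self-intersection formula, $[\Delta_Y]$ restricts on $Y\times_BY$ to $\chi(B)\cdot[\Delta_{Y/B}]\cup\pt_B$. So the class displayed above restricts on $W$ to $\chi(B)\cdot c\cup q^*\pt_B$. The claim follows because $\chi(B)\neq0$.

\emph{Step 2: we have $\iota^*c\in\Fil_1$.} By Step 1 and Lemma~\ref{l:fil}.3, there is $c'\in\Fil_1H^2(W,C)$ with $(c-c')\cup q^*\pt_B=0$. By the projection formula, $\iota^*(c-c')$ is orthogonal to the image of $\iota^*$ in $H^*(W_b,C)$. We now use two theorems of Deligne \cite[4.1.1, 4.2.6]{Del}, via the Lefschetz principle. The image of $\iota^*$ is the space of invariants under the monodromy of the locus in $B$ over which $q$ is smooth, and this monodromy action is semisimple. So the Poincar\'e pairing is perfect on the image of $\iota^*$. We conclude that $\iota^*c=\iota^*c'\in\Fil_1$.

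\emph{Step 3.} Let $r$ be the genus of $Y_b$. Choose a basis $e_1,\dots,e_{2r}$ of $H^1(Y_b,C)$ whose first $r$ members span $\Fil_0$. This subspace is Lagrangian. Hence $\HT(e_i^\vee)=0$ for $i>r$, while the forms $\HT(e_i^\vee)$ with $i\leq r$ are a basis of $H^0(Y_b,\Omega^1)$. By Step 2, the image of $c|_{X'\times Y_b}$ in $\gr_2$ vanishes. Its K\"unneth component in $H^0(X',\Omega^1)\otimes H^0(Y_b,\Omega^1)$ is
\[\sum_{i\leq r}\pm\HT(\alpha'^*e_i)\otimes\HT(e_i^\vee).\]
So $\HT(\alpha'^*e_i)=0$ for $i\leq r$. This proves (i).

Suppose that (ii) fails. The space $H^2(Y_b,C)$ is spanned by products of classes of degree one, so $(\alpha^*h)|_{X'}\in\Fil_0$. Thus the image $\eta\in H^1(X,\Omega^1)$ of $\alpha^*h$ in $\gr_1$ restricts to zero on $X'$. By the projection formula in Hodge cohomology, $\eta\cup[X']=0$. The components of $X_b$ are algebraically equivalent, as they are fibres of the Stein factorisation of $f$. Hence $\eta\cup[X_b]=0$. By \eqref{eq:pt}, this class is a non-zero multiple of the image of $\alpha^*\pt_Y$ in $\gr_n$. This contradicts non-degeneracy.
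\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{t:A}]
Let $f\colon X\to Y$ be dominant. Then $f_*$ is Hodge--Tate by functoriality. It is non-degenerate because $f^*$ is injective and strict. By Lemma~\ref{l:points}, the class of $f_*$ determines $f$.

Conversely, let $\alpha$ be non-degenerate and Hodge--Tate. We use induction on $n=\dim Y$, the case $n=0$ being trivial. If $n=1$, then $\pt_Y$ is a product of classes of degree one. So non-degeneracy implies condition (ii), and Proposition~\ref{p:curve} applies.

Let $n\geq2$. By induction, $\rho_*\alpha$ is induced by a dominant morphism $f\colon X\to B$. We descend $X$, $f$ and the tower of $Y$ to a countable algebraically closed subfield $k_0\subseteq C$. This does not change the fundamental groups. Let $\wt b$ be the $\rho_*\alpha$-point, and let $k$, $X'$, $G'$ and $\alpha'$ be as in the construction around \eqref{eq:G'}.

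Choose a $k_0$-embedding $k\to C$. It defines a point $b\in B(C)$ over which $f$ is smooth. By Propositions~\ref{p:fibre} and~\ref{p:curve}, the homomorphism $\alpha'$ is induced by a dominant morphism $X'_C\to Y_b$. By Lemma~\ref{l:points}, applied over $k$, there is a unique $\alpha'$-point $\wt y\in\wt Y(\overline L)$ over $\wt b$.

For $\sigma\in G$, consider the point $\sigma(\wt y)\cdot\alpha(\sigma)^{-1}$. It lies over $\wt b$, because $\wt b$ is a $\rho_*\alpha$-point. It is equivariant under $G'$, because $G'$ is normal in $G$. So it is again an $\alpha'$-point, and hence equal to $\wt y$. Thus $\wt y$ is an $\alpha$-point, and $\alpha$ is induced by a dominant morphism.

For the last assertion of the theorem, apply the bijection to $\alpha$ and to $\alpha^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Galois}]
Embed $K$ into a complete discretely valued field $K'$ of mixed characteristic with perfect residue field. Let $C\supseteq\overline K$ be a completed algebraic closure of $K'$. For a smooth projective scheme over a finite extension of $K'$, the Hodge--Tate filtration is Galois stable, and $\gr_j$ is a sum of copies of $C(-j)$. By Tate's theorem \cite[\S3.3]{Tat}, there are no non-zero equivariant maps and no non-split extensions between different twists. So the filtration splits uniquely, and every $C$-linear map that commutes with an open subgroup of the Galois group respects the resulting grading.

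Now let $\alpha$ be a homomorphism as in the corollary. Each finite \'etale cover is defined over a finite extension of $K$. So each map \eqref{eq:alpha} commutes with an open subgroup of the Galois group of $K'$. Hence the restriction of $\alpha$ to geometric fundamental groups is Hodge--Tate. It is non-degenerate, since $\alpha^*\pt_Y$ is non-zero and of degree $n$ for the grading.

By Theorem~\ref{t:A} and Lemma~\ref{l:points}, there is a unique $\alpha$-point $\wt y$ over $\overline K$. The absolute Galois group of $\overline K(X)$ is normal in that of $K(X)$. As in the previous proof, uniqueness therefore shows that $\wt y$ is equivariant under the larger group, where we regard $\wt Y$ as a $\pi_1(Y)$-torsor over $Y$. So $\alpha$ is induced by a dominant $K$-morphism, which is unique by Lemma~\ref{l:points}. Conversely, dominant morphisms are injective on cohomology, so they satisfy the condition on $H^{2n}$.
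\end{proof}

\end{document}
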